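# The sharp Gevrey weight for nonlinear Landau damping in boxes of any size and dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider perturbations of size $\varepsilon$ of a Penrose-stable equilibrium of the Vlasov–Yukawa equation on a torus of side $2\pi L$, with $1\le L\le\infty$, in any dimension $d\ge1$. We show that the regularity needed for Landau damping is given by the Fourier weight $e^{K\Psi}$, where
$$\Psi(r)=\min\{(\varepsilon rL^{1-d})^{1/2},(\varepsilon rL^{2-d})^{1/3}\}.$$
For large $K$, global damping estimates hold uniformly in $L$ and $\varepsilon$. For small $K$ and even equilibria, they fail for the nonlinear equation. This sharpens a theorem of He and Luo and extends it from $d\ge3$ to all dimensions. The case $d=1$, $L=\infty$ gives Landau damping on the real line near nontrivial equilibria, in the optimal class Gevrey-2.

## 1. Introduction

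### 1.1 Setting

Let $\mathbb T_L^d=\mathbb R^d/(2\pi L\mathbb Z)^d$ and $\mathbb T^d_\infty=\mathbb R^d$. On $\mathbb T^d_L\times\mathbb R^d$ we study
$$\partial_th+v\cdot\nabla_xh+E\cdot\nabla_v(\mu+h)=0,\qquad \hat E=-ikW(k)\hat\rho,\qquad \rho=\int h\,dv. \tag{1.1}$$
The symbol $W$ is real and even, with $|W(k)|\le C_W(1+|k|)^{-2}$. The main example is the Yukawa symbol $(1+|k|^2)^{-1}$. For $L=1$ the Coulomb interaction is also covered.

Fourier transforms carry the factor $(2\pi)^{-d}$ in $x$ and no factor in $v$. The notation $\int dk$ means $L^{-d}\sum_{k\in(\mathbb Z/L)^d}$. If $L=\infty$ it means the Lebesgue integral, and pointwise statements hold for almost every $k$.

We write $z=(k,\eta)$, $|z|=|k|+|\eta|$, $\langle\cdot\rangle=1+|\cdot|$ and $m=\lfloor d/2\rfloor+1$. The space $H^j_m$ consists of the $f$ with $v^\alpha f\in H^j_{x,v}$ for all $|\alpha|\le m$.

Set $\beta=1/3$ if $d\ge2$ or $L=1$, and $\beta=1/2$ otherwise. We assume that the real equilibrium $\mu(v)$ satisfies the following for some $\nu,c_P>0$.

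- **(H1)** $e^{\nu|\eta|^\beta}\hat\mu\in L^\infty$, and $e^{\nu|\eta|^\beta}\partial^\alpha(\eta\hat\mu)\in L^2$ for $|\alpha|\le m$.
- **(H2)** $\big|1+\int_0^\infty e^{-\zeta t}W(k)|k|^2t\,\hat\mu(kt)\,dt\big|\ge c_P$ for $\operatorname{Re}\zeta\ge0$ and all frequencies $k\ne0$.

Data are measured in the norms
$$\|h\|_{N,\Psi}=\sum_{|\alpha|\le m}\big\|\langle z\rangle^Ne^{\Psi(|z|)}\partial_\eta^\alpha\hat h\big\|_{L^2}+\big\|\langle z\rangle^Ne^{\Psi(|z|)}\hat h\big\|_{L^\infty}.$$

### 1.2 Known results

**Large boxes.** He and Luo [HL, Theorem 1.1] proved damping and scattering uniformly in $L\ge5$ for $d\ge3$. They assume an integer Sobolev index $N\ge\frac52d+11$, and smallness in $L^2_{x,v}\cap L^1_xL^2_v$ with the exponent
$$\lambda_0\min\{(r/L^{d-1-\kappa})^{1/2},(r/L^{d-2-\kappa})^{1/3}\},\qquad \lambda_0,\kappa>0\ \text{fixed}. \tag{1.2}$$
They also control Sobolev data up to time $c\varepsilon^{-1}L^{d-1}$. Their lower bounds concern a positive majorant of the echo operator, not solutions of (1.1).

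**A fixed torus.** After [MV, BMM1, GNR], Ionescu, Pausader, Wang and Widmayer [IPWW] reached Gevrey-3 with a fixed radius. Bedrossian [B] constructed nonlinear echo chains. He also sketched a proof of damping with radius $K\varepsilon^{1/3}$ for $d=1$ and small $\mu$. Zillinger [Z] identified Gevrey-3 as a linear threshold. Luo [L] recently constructed a Vlasov–Poisson solution on $\mathbb T^3$ with data of radius comparable to $\varepsilon^{1/3}$ and a diverging Sobolev norm.

**The whole space.** Finite regularity suffices for $d\ge3$ [BMM2, HNR] and for $d=2$ [HNX]. For $d=1$, Wei [W] proved global stability of the vacuum in Gevrey-2. I know of no global result on the line near a nontrivial equilibrium.

### 1.3 New results

From now on
$$\Psi(r)=\Psi_{\varepsilon,L}(r)=\min\{(\varepsilon rL^{1-d})^{1/2},(\varepsilon rL^{2-d})^{1/3}\}.$$
For $L=\infty$ this means $\Psi=\sqrt{\varepsilon r}$ if $d=1$, and $\Psi=0$ if $d\ge2$. Let $g(t,x,v)=h(t,x+tv,v)$.

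**Theorem 1 (damping).** Let $d\ge1$ and $N\ge2d+13$, and assume (H1)–(H2). There are $K,C,\varepsilon_0>0$, independent of $L\in[1,\infty]$, with the following property. If $h_0$ is real and
$$\|h_0\|_{N,K\Psi}\le\varepsilon\le\varepsilon_0,$$
then (1.1) has a unique global solution with $g\in C([0,\infty);H^{d+4}_m)$, and
$$|\hat\rho(t,k)|\le C\varepsilon\,(1+|k|\langle t\rangle)^{-(N-6)}e^{-\Psi(|k|\langle t\rangle)}. \tag{1.3}$$
In particular, with $\bar\rho$ the spatial mean (zero if $L=\infty$),
$$\|\rho(t)-\bar\rho\|_{L^\infty}\le C\varepsilon\begin{cases}\langle t\rangle^{-d},&t\le L,\\ L^{-d}(t/L)^{-(N-6)}e^{-\Psi(t/L)},&t\ge L.\end{cases} \tag{1.4}$$
Moreover, there is a profile $g_+$ such that:

- if $d\ge2$, then $\|g(t)-g_+\|_{H^{N-d-8}_m}\le C\varepsilon\langle t\rangle^{-d/2}$;
- if $d=1$, then $\big\|g\big(t,x-\int_0^tsE(s,x+sv)\,ds,v\big)-g_+\big\|_{L^\infty}\le C\varepsilon\langle t\rangle^{-9/10}$.

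**Theorem 2 (sharpness).** Assume in addition that $W=(1+|k|^2)^{-1}$ and that $\mu$ is even. There are $c_0,C_0>0$, independent of $L$ and of $\varepsilon\in(0,1]$, with the following property. For every $r\ge2$ with $\Psi(r)\ge C_0\log r$, there is a real datum with $\|h_0\|_{N,c_0\Psi}\le\varepsilon$ whose solution is smooth on an interval $[0,t_1]$, $t_1\le r$, and satisfies
$$\sup\{|\hat\rho(t,k)|:\ t\le t_1,\ r\le|k|t\le2r\}\ge r^{-8}.$$

If $\Psi\not\equiv0$, all large $r$ are admissible. Since $N-6\ge9$, even the polynomial part of (1.3) then fails, for every $C$, when $K$ is replaced by $c_0$.

**Corollary 3 (Sobolev lifespan).** Let $d\ge2$, $L<\infty$ and $T_0=\varepsilon^{-1}L^{d-1}$. Assume (H1)–(H2) and $N\ge 2d+13$. If $\|h_0\|_{N,0}\le\varepsilon\le\varepsilon_0$, then (1.3) without the exponential factor holds for $t\le cT_0$. In the setting of Theorem 2, it fails for some such datum before time $CT_0\log^3T_0$.

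Theorem 1 contains [HL, Theorem 1.1]. Indeed, their norm controls ours for small $\varepsilon$, and $\lceil\frac52d+11\rceil\ge2d+13$ for $d\ge3$. The improvements are as follows.

1. Dimensions $1$ and $2$ are included, and so is the real line.
2. The loss $L^\kappa$ is removed and the radius shrinks with the amplitude. Our exponent is at most $C(\varepsilon L^{-\kappa})^{1/3}$ times (1.2). For $L=1$ we obtain radius $K\varepsilon^{1/3}$ in all dimensions, with no smallness of $\mu$.
3. The exponent is optimal for the nonlinear equation up to the constant $K$, in both its Gevrey-2 and its Gevrey-3 range.

The Sobolev index is not optimized. Unlike [L], Theorem 2 is a finite-time statement and does not impose $\mu+h_0\ge0$.

The bootstrap follows the scheme of [BMM1, BMM2], and the time-dependent radius adapts those of [IPWW, HL]. There are three further ingredients:

- an anisotropic weight that tolerates modified scattering;
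- a tube count that replaces the lattice geometry of [HL];
- a top-order estimate that uses the decay of the weight to recover a derivative when $d=1$.

Theorem 2 uses a background wave and a high-frequency seed, as in [B]. The background is field-free, as in [Z].

## 2. Preliminaries

Set
$$\delta=\tfrac1{100},\qquad z_\ell(t)=(\ell,t\ell),\qquad t_L=\min(\langle t\rangle,L),\qquad \chi(t)=\langle t\rangle/t_L.$$
Thus $|z_\ell(t)|=|\ell|\langle t\rangle$, and $\langle z_\ell(t)\rangle\ge\chi(t)$ for $\ell\neq0$. The vector $\xi=\eta-tk$ takes the same value at $z$ and at $z-z_\ell(t)$. The profile satisfies
$$\partial_t\hat g(t,z)=-i\hat E(t,k)\cdot\xi\,\hat\mu(\xi)-i\int\hat E(t,\ell)\cdot\xi\;\hat g(t,z-z_\ell(t))\,d\ell. \tag{2.1}$$
Put $\kappa_k(y)=W(k)\,y\,\hat\mu(yk/|k|)$ for $y>0$. Since $\hat\rho(t,k)=\hat g(t,z_k(t))$,
$$\hat\rho(t,k)+\int_0^t|k|\kappa_k(|k|(t-s))\hat\rho(s,k)\,ds=\hat h_0(k,tk)+\mathcal N(t,k), \tag{2.2}$$
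where
$$\mathcal N(t,k)=-i\int_0^t\!\!\int\hat E(s,\ell)\cdot k(t-s)\,\hat g(s,z_k(t)-z_\ell(s))\,d\ell\,ds.$$
The mode $\hat\rho(t,0)$ is constant and creates no field, so we ignore it.

**Lemma 4.** The operator on the left of (2.2) has the inverse
$$\mathcal RF(t,k)=F(t,k)+\int_0^t|k|G_k(|k|(t-s))F(s,k)\,ds,$$
where $\int_0^\infty e^{\nu y^\beta/2}|G_k(y)|\,dy\lesssim\langle k\rangle^{-2}$.

*Proof.* Consider the convolution algebra $\mathcal A=\mathbb C\delta_0\oplus L^1(\mathbb R_+,e^{\nu y^\beta/2}dy)$. Its weight is submultiplicative and subexponential. By the Paley–Wiener–Gelfand theorem [GLS, Chapter 4], $\delta_0+\kappa$ is invertible in $\mathcal A$ if its Laplace transform has no zero in $\operatorname{Re}\zeta\ge0$.

Consider the kernels $cy\hat\mu(ye)$ with $|c|\le C_W$ and $|e|=1$. Those obeying the lower bound in (H2) form a compact subset of $\mathcal A$, independent of $L$. Inversion is continuous, so the inverses $\delta_0+G_k$ are uniformly bounded. Finally, $G_k=-\kappa_k*(\delta_0+G_k)$. ∎

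**Lattice sums.** If a positive function varies by a bounded factor on cubes of side $1/L$, its lattice and Lebesgue integrals are comparable. Also $|z-z_\ell(t)|\ge\frac12t_L|\ell-\ell_0|$, with $\ell_0=k$ or $\ell_0=\eta/t$. Hence
$$\int\langle z-z_\ell(t)\rangle^{-q}d\ell\lesssim t_L^{-d}\qquad(q>d). \tag{2.3}$$
For $a\ge0$ and $q>d+a$ we also have
$$\int_{\ell\ne0}|\ell|^a\langle z_\ell(t)\rangle^{-q}d\ell\lesssim\langle t\rangle^{-d-a}\chi^{-(q-d-a)}. \tag{2.4}$$
For $\langle t\rangle\le L$ this follows from (2.3). For $\langle t\rangle>L$, sum $L^{-d}|\ell|^{a-q}\langle t\rangle^{-q}$ directly.

**Traces.** Suppose $w(\eta)\sim w(\eta')$ whenever $|\eta-\eta'|\le1$. Sobolev embedding on unit balls gives, for all $k$ and $\eta_0$,
$$\sup_\eta|wF|^2+\int_{\mathbb R}|k|\,|(wF)(\eta_0+tk)|^2dt\lesssim\sum_{|\alpha|\le m}\|w\,\partial^\alpha F\|_{L^2_\eta}^2. \tag{2.5}$$

## 3. The weight

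Let $A\ge16$ be a large constant, to be fixed before $\varepsilon_0$. **Implicit constants never depend on $A$, $L$, $\varepsilon$ or time.** Define $\Phi(r)\ge0$ and $k_*(r)$ by
$$\Phi^2k_*=A\varepsilon L^{1-d}r,\qquad k_*=1+\Phi/L. \tag{3.1}$$
Then $2\Psi\le\Phi\le A^{1/2}\Psi$ and $\frac13\Phi\le r\Phi'\le\frac12\Phi$. We set $K=3A^{1/2}$, and take $A\varepsilon_0$ so small that
$$\Phi(r)\le\sqrt r,\qquad 3\Phi(r)\le\nu r^\beta/4.$$
Define
$$\lambda(t,r)=\Phi(r)\Big[1+\langle t\rangle^{-\delta}+\frac1{1+\mathsf x^\delta}\Big],\qquad \mathsf x=\frac{\langle t\rangle k_*(r)}r,\qquad \vartheta(t,r)=\min(\mathsf x,\mathsf x^{-1}).$$
Since $r\partial_r\log\mathsf x\in[-1,-\frac12]$, differentiation gives
$$\Phi\le\lambda\le3\Phi,\qquad \tfrac13\lambda\le r\partial_r\lambda\le\tfrac23\lambda,\qquad -\partial_t\lambda\sim\frac{\Phi}{\langle t\rangle}\big(\langle t\rangle^{-\delta}+\vartheta^\delta\big). \tag{3.2}$$
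With $\Lambda=\langle t\rangle^\delta$, put
$$R(t,z)=\frac{|z|^2}{\Lambda|k|+|\eta|},\qquad \phi(t,z)=\lambda(t,R(t,z)),\qquad\gamma=-\partial_t\phi.$$
The function $R$ is nonincreasing in $t$, and
$$|z|/\Lambda\le R\le|z|,\qquad R(t,z_k(t))\ge\tfrac12|z_k(t)|.$$
Its decay in the $k$ direction will absorb the long-range drift in dimension one.

**Lemma 5.**

(a) We have $\phi(t,z)\le K\Psi(|z|)$ and $\phi(t,z_k(t))\ge\Psi(|k|\langle t\rangle)$. Also $|\phi(t,k,\eta)-\phi(t,k,\eta')|\le3\Phi(|\eta-\eta'|)$.

(b) If $z=z'+z_\ell(t)$, then $\phi(t,z)\le\phi(t,z')+\phi(t,z_\ell(t))$.

(c) $\gamma(t,z)\gtrsim\langle t\rangle^{-1-2\delta}\Phi(|z|)$.

(d) If $z=z'+z_\ell(t)$ and $|z_\ell|\le|z'|/2$, then
$$|\xi|\,|\phi(t,z)-\phi(t,z')|\lesssim\langle t\rangle^2|z_\ell|\sqrt{\gamma(t,z)\gamma(t,z')}.$$

(e) If $s\le t$, $z=z_k(t)$ and $r=|z|$, then
$$\Delta:=\phi(s,z)-\phi(t,z)\gtrsim\Phi(r)\frac{t-s}{\langle t\rangle}\big(\langle s\rangle^{-\delta}+\vartheta(s,r)^\delta\big).$$

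*Proof.* Write $R=F(|k|,|\eta|)$ with $F(u,y)=(u+y)^2/(\Lambda u+y)$. On the positive quadrant $F$ is convex and homogeneous of degree one, hence subadditive. With $q=(u+y)/(\Lambda u+y)\in(0,1]$,
$$F_y=2q-q^2\in[0,1],\qquad F_u=2q-\Lambda q^2.$$
So $F_u\ge0$ if $\Lambda\le2$, and $F_u\ge-\Lambda$ always. By (3.2), $\lambda$ is nondecreasing in $r$ and $\lambda/r^{2/3}$ is nonincreasing. Thus $\lambda$ is subadditive both as a function of $r^{2/3}$ and as a function of $r$. Part (a) follows.

(b) Let $r_-\le r_+$ be the two numbers $R(z')$ and $R(z_\ell)$, and write $z'=(k',\eta')$. The properties of $F$ give
$$R(z)\le r_++r_-+\mathbf 1_{\Lambda>2}\,2\Lambda\min(|k'|,|\ell|).$$
The minimum is at most $\Lambda r_-$, and also at most $2r_+/\langle t\rangle=2\Lambda^{-100}r_+$. The last term is therefore at most $\frac12r_-^{2/3}r_+^{1/3}$. Hence
$$R(z)\le r_++\tfrac32r_-^{2/3}r_+^{1/3}\le(r_+^{2/3}+r_-^{2/3})^{3/2},$$
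which proves (b).

(c) We have $-\partial_t\log R\ge\delta\langle t\rangle^{-1}|k|/|z|$. So (3.2) gives
$$\gamma\gtrsim\Phi(R)\Big(\langle t\rangle^{-1-\delta}+\frac{|k|}{\langle t\rangle|z|}\Big)\gtrsim\frac{\Phi(R)\,|\xi|}{\langle t\rangle^2|z|}. \tag{3.3}$$
The first inequality and $\Phi(R)\ge\Lambda^{-1/2}\Phi(|z|)$ prove (c).

(d) Since $\Lambda|\ell|+t|\ell|\le2|z_\ell|$, the function $\log R$ varies by $O(|z_\ell|/|z'|)$ on the segment from $z'$ to $z$. Thus $R(z)\sim R(z')$ and $|\phi(z)-\phi(z')|\lesssim\Phi(R(z'))|z_\ell|/|z'|$. Now apply (3.3) at both points.

(e) We have $\Delta\ge\lambda(s,R(t,z))-\lambda(t,R(t,z))$ and $R(t,z)\sim r$. Integrate (3.2) over $[s,\min(t,s+\langle s\rangle)]$. ∎

## 4. The bootstrap and the profile

Let $w_j=\langle z\rangle^je^{\phi}$. A weight multiplying $\hat\rho$, $\hat E$ or $\mathcal N$ at $(t,k)$ is evaluated at $(t,z_k(t))$. For a function $P(r)$, put
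$$\|g\|_P^2=\sum_{|\alpha|\le m}\|P(|z|)e^\phi\partial_\eta^\alpha\hat g\|_{L^2}^2,\qquad\|E\|_P=\|Pe^\phi\hat E\|_{L^2_k}.$$
We write $\|\cdot\|_j$ when $P=\langle r\rangle^j$. By Lemma 5(a), all weights used below are admissible in (2.5). Set
$$\sigma=N-6\ge2d+7,\qquad j_0=d+5,\qquad D(t)=\||k|^{1/2}w_{N-1}\hat\rho(t)\|_{L^2_k}.$$

In Sections 4 and 5 we consider a solution on $[0,T]$ for which all these norms are finite. Section 6 removes this assumption. We make the **bootstrap hypothesis**
$$\sup_{t\le T,\ k\ne0}w_\sigma|\hat\rho|+\|D\|_{L^2(0,T)}\le2C_1\varepsilon. \tag{4.1}$$
Implicit constants may now depend on $C_1$. By (2.4),
$$\|w_j\hat E\|_{L^1}\lesssim\varepsilon\langle t\rangle^{-d-1}\chi^{-(\sigma-j-d-1)}\qquad(j<\sigma-d-1), \tag{4.2}$$
$$\|E\|_j\lesssim\varepsilon\langle t\rangle^{-d/2-1}\chi^{-(\sigma-j-d/2-1)}\qquad(j<\sigma-\tfrac d2-1). \tag{4.3}$$

**Lemma 6 (energy inequality).** Take either $P=P_\pm=\langle r\rangle^j$ with $0\le j\le N$, or
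$$P=\langle r\rangle^N\langle\Phi(r)\rangle^{-2},\qquad P_\pm=P\,\langle\Phi(r)\rangle^{\pm1/2}. \tag{4.4}$$
Let $\Theta=1+\langle t\rangle t_L^{-d/2}\|g\|_{j_0}$. Then
$$\frac d{dt}\|g\|_P^2+\|g\|_{P\sqrt\gamma}^2\le C\varepsilon\langle t\rangle^{-d}\chi^{-1}\|g\|_P^2+C\Theta\|E\|_{P_-}\|g\|_{P_+}.$$

*Proof.* Each of $P,P_\pm$ has a bounded logarithmic derivative $r\partial_r\log$, and is nondecreasing up to a constant factor. Put $w=Pe^\phi$. Apply $\partial_\eta^\alpha$ to (2.1) and pair with $w^2\partial^\alpha_\eta\hat g$. The time derivative of the weight produces $2\|g\|^2_{P\sqrt\gamma}$ on the left.

By Lemma 5(a), (H1) and $P^2=P_-P_+$, the term containing $\mu$ is $O(\|E\|_{P_-}\|g\|_{P_+})$.

The operator $E(t,x+tv)\cdot(\nabla_v-t\nabla_x)$ is skew-adjoint. So, with $z'=z-z_\ell$ and $\mathsf g=\sum_{|\alpha|\le m}|\partial^\alpha_\eta\hat g|$, the other terms are bounded by
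$$C\iint|\hat E(\ell)|\,\big(|\xi|\,|w(z)-w(z')|+w(z)\big)\,\mathsf g(z')\,w(z)\mathsf g(z)\,d\ell\,dz.$$
Note that $|\xi|\le\langle t\rangle|z'|$.

Where $|z_\ell|\le|z'|/2$, Lemma 5(b),(d) bounds the bracket by
$$Cw_1(z_\ell)\,w(z')\big(\langle t\rangle+\langle t\rangle^2\sqrt{\gamma(z)\gamma(z')}\big).$$
By Young's inequality and (4.2), this region contributes at most
$$C\varepsilon\langle t\rangle^{-d}\chi^{-1}\|g\|_P^2+C\varepsilon\|g\|_{P\sqrt\gamma}^2.$$
The second term is absorbed on the left.

Where $|z_\ell|>|z'|/2$, we have $|z|,|z'|\le3|z_\ell|$. Use Lemma 5(b), $P\le P_+$ and $P\lesssim\langle r\rangle P_-$. The bracket times $w(z)$ is then at most
$$C\langle t\rangle\,(P_-e^\phi)(z_\ell)\;w_2(z')\;(P_+e^\phi)(z).$$
Write $w_2=\langle z'\rangle^{-d-3}w_{j_0}$ and apply Cauchy–Schwarz in $\ell$ with (2.3). This region contributes at most $C\langle t\rangle t_L^{-d/2}\|g\|_{j_0}\|E\|_{P_-}\|g\|_{P_+}$. ∎

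In particular,
$$\tfrac d{dt}\|g\|_j\lesssim\varepsilon\langle t\rangle^{-d}\chi^{-1}\|g\|_j+\Theta\|E\|_j. \tag{4.5}$$
By (4.3), $\langle t\rangle t_L^{-d/2}\|E\|_{j_0}\lesssim\varepsilon\langle t\rangle^{-d}\chi^{-1}$. Also $\int_0^t\langle s\rangle^{-1}\chi^{-1}ds\le1+\log t_L$. Gronwall's lemma therefore gives
$$\|g\|_{j_0}\lesssim\varepsilon\quad(d\ge2),\qquad\|g\|_{j_0}\lesssim\varepsilon\,t_L^\delta\quad(d=1). \tag{4.6}$$

**Lemma 7 (pointwise bound).** Let $\underline k=\min(|k|,1)$ and $M(t,k)=1+\mathbf 1_{d=1}\,\varepsilon^2\underline k^2t_L^{2/3}$. Then
$$w_{d+3}|\hat g(t,k,\eta)|\lesssim\varepsilon M(t,k).$$

*Proof.* Let $Q_j(t,k)=\sup_\eta w_j|\hat g|$, and integrate (2.1) in time. The weights decrease in time. By (4.1), (H1) and Lemma 5(a), the linear term contributes at most $C\varepsilon\int|k|\langle\eta-sk\rangle^{-2}ds\lesssim\varepsilon$. Since $|\eta-sk|\le\langle z\rangle(1+s\underline k)$, Lemma 5(b) gives, for $j\le\sigma$,
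$$Q_j(t,k)\lesssim\varepsilon+\int_0^t(1+s\underline k)\int|w_{j+1}\hat E(s,\ell)|\,Q_{j+1}(s,k-\ell)\,d\ell\,ds.$$

First take $j=d+4$. Cauchy–Schwarz, (2.5), (4.3) and (4.6) bound the inner integral by $C\varepsilon^2\langle s\rangle^{-3/2}\chi^{-1}s_L^\delta$. Hence $Q_{d+4}(t,k)\lesssim\varepsilon(1+\varepsilon\underline k\,t_L^{2/3})$. In particular,
$$Q_{d+4}(s,k-\ell)\lesssim\varepsilon(1+\varepsilon\underline k\,s_L^{2/3})\langle z_\ell(s)\rangle.$$

Now take $j=d+3$, and use (4.2) at level $d+5$:
$$Q_{d+3}(t,k)\lesssim\varepsilon+\varepsilon^2\int_0^t(1+s\underline k)(1+\varepsilon\underline k\,s_L^{2/3})\langle s\rangle^{-d-1}\chi^{-1}ds.$$
For $d\ge2$ this is $O(\varepsilon)$. For $d=1$ it is at most $C\varepsilon\big(1+\varepsilon\underline k\log(2t_L)+\varepsilon^2\underline k^2t_L^{2/3}\big)\lesssim\varepsilon M$. ∎

## 5. The density

In the integral defining $\mathcal N$, write
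$$z=z_k(t),\qquad r=|k|\langle t\rangle,\qquad z'=z-z_\ell(s)=(p,y),\qquad\xi=k(t-s)=y-sp.$$
By Lemma 5(b), with $\Delta$ as in Lemma 5(e),
$$e^{\phi(t,z)}\le e^{-\Delta}\,e^{\phi(s,z_\ell(s))}\,e^{\phi(s,z')}. \tag{5.1}$$
Let $\mathcal N_{\rm HL}$ be the part of $\mathcal N$ where $|z'|\le|z_\ell(s)|/2$, and let $\mathcal N_{\rm LH}$ be the rest.

### 5.1 Echoes

**Lemma 8.** $\||k|^{1/2}w_{N-1}\mathcal N_{\rm HL}\|_{L^2_{t,k}}\lesssim(\varepsilon+A^{-1})\,\varepsilon$.

*Proof.* In this region $r\sim|\ell|\langle s\rangle$, so $|k|\lesssim|\ell|$. By (5.1) and Lemma 7, it suffices to bound the $L^2$ norm of the operator with kernel $|k|^{1/2}|\ell|^{1/2}\mathcal K$, where
$$\mathcal K=\varepsilon\langle\ell\rangle^{-2}|\xi|\langle z'\rangle^{-d-3}M(s,p)\,e^{-\Delta}$$
is restricted to the region. By Cauchy–Schwarz, it is enough to show that the row and column integrals satisfy
$$\sup_{t,k}\iint|\ell|\,\mathcal K\,ds\,d\ell+\sup_{s,\ell}\iint|k|\,\mathcal K\,dt\,dk\lesssim\varepsilon+A^{-1}.$$

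*Step 1: the part $|\xi|\le4\langle z'\rangle$.* Here $|p|\langle s\rangle\lesssim\langle z'\rangle$. So $M\lesssim\langle z'\rangle^{2/3}$ and $\mathcal K\lesssim\varepsilon\langle z'\rangle^{-d-4/3}$. Since $y=kt-\ell s$, the time integration leaves $\varepsilon\langle p\rangle^{-d-1/3}$. Both integrals are $O(\varepsilon)$.

*Step 2: the part $|\xi|>4\langle z'\rangle$.* Here $|\xi|\sim s|p|$, $s\ge3$ and $p\ne0$. Moreover
$$\frac{t-s}{\langle t\rangle}=\frac{|\xi|}r\sim\frac{|p|}{|\ell|}.$$
Thus $|p|\lesssim|\ell|$, and so $|\ell|\sim|k|+|p|$.

Split into pieces $q\le|p|<2q$, with $q\ge1/(2L)$ dyadic. Fix $q$ and either $(t,k)$ or $(s,\ell)$. Then $r$, $n:=|\ell|$ and $s\sim r/n$ are determined up to bounded factors, and we treat them as constants on the piece. Lemma 5(e) gives $\Delta\ge c\Gamma$, where
$$\Gamma=\Phi(r)\,\vartheta^\delta q/n,\qquad\vartheta=\min(n/k_*,k_*/n),\qquad k_*=k_*(r).$$

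We have $|y|\ge s\operatorname{dist}(\ell,\mathbb Rk)$ and $\int|\ell|\langle y\rangle^{-4/3}ds\lesssim1$. So, on the piece,
$$\iint|\ell|\langle y\rangle^{-d-2/3}ds\,d\ell\lesssim\int_{|\ell-k|<2q}\langle s_L\operatorname{dist}(\ell,\mathbb Rk)\rangle^{-d+2/3}d\ell\lesssim q\,s_L^{1-d}.$$
The last step compares the lattice sum with a Lebesgue integral, which is allowed because $s_L\le L$ and $q\ge1/(2L)$. The same bound holds for $\iint|k|\langle y\rangle^{-d-2/3}dt\,dk$, because $|y|\ge t\operatorname{dist}(k,\mathbb R\ell)$ and $t\ge s$.

The piece therefore contributes at most a constant times
$$J_q=\varepsilon\,s\,s_L^{1-d}\,q^2\langle q\rangle^{-7/3}\langle n\rangle^{-2}Me^{-c\Gamma}. \tag{5.2}$$

*Step 3: summation over $q$.* If $d\ge2$, then $M=1$ and $s\,s_L^{1-d}\le1+sL^{1-d}$. The term $1$ contributes $O(\varepsilon)$ in total. In every dimension it thus remains to sum
$$J_q'=\varepsilon L^{1-d}s\,q^2\langle n\rangle^{-2}Me^{-c\Gamma}.$$
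By (3.1),
$$\varepsilon L^{1-d}s\,q^2\sim A^{-1}k_*n\,\vartheta^{-2\delta}\Gamma^2. \tag{5.3}$$
We claim that
$$k_*n\langle n\rangle^{-2}\lesssim\vartheta\langle\Gamma\rangle^3,\qquad M\lesssim\vartheta^{-\frac23(1+2\delta)}\langle\Gamma\rangle^2. \tag{5.4}$$

The first bound is immediate if $n\ge k_*$ or $k_*\le2$. Otherwise $\Phi\ge Lk_*/2$, so $\Gamma\gtrsim\vartheta^{\delta-1}$. Then $k_*n\langle n\rangle^{-2}\le\vartheta^{-1}\lesssim\vartheta\langle\Gamma\rangle^3$.

For the second bound we may assume $d=1$. Then $M\lesssim1+\min(\varepsilon sq^2,qL)^{2/3}$.

- If $k_*\le2$, then $n\le2/\vartheta$, and (5.3) gives $\varepsilon sq^2\lesssim\vartheta^{-1-2\delta}\Gamma^2$.
- If $k_*>2$, then $qL=\Gamma nL/(\Phi\vartheta^\delta)\lesssim\vartheta^{-1-\delta}\Gamma$.

This proves (5.4). Since $1-2\delta-\frac23(1+2\delta)>\frac14$, we obtain
$$J'_q\lesssim A^{-1}\vartheta^{1/4}\,\Gamma^2e^{-c\Gamma/2}.$$

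In a column, and in the part $q\le|k|$ of a row, $n$ and $\vartheta$ are essentially fixed and $\Gamma$ is proportional to $q$. Then $\sum_q\Gamma^2e^{-c\Gamma/2}\lesssim1$. In the part $q>|k|$ of a row, $n\sim q$ and $k_*$ is fixed. Then $\sum_q\vartheta^{1/4}\lesssim1$. In all cases $\sum_qJ'_q\lesssim A^{-1}$. ∎

### 5.2 The low–high term

**Lemma 9.** $\||k|^{1/2}w_{N-1}\mathcal N_{\rm LH}\|_{L^2_{t,k}}\lesssim\varepsilon^{4/3}$.

*Proof.* Use the weights (4.4). Put $Y=\|g\|_P$, $U=\|g\|_{P_+}$ and $\omega=\langle t\rangle^{-d+3\delta}\chi^{-2}$.

*Step 1: the top energy.* For every $n>0$,
$$n^{1/2}\langle n\rangle^{-2}\,\frac{1+n\langle t\rangle}{\langle\Phi(n\langle t\rangle)\rangle^{5/2}}\lesssim\frac{\langle t\rangle}{\langle\Phi(\langle t\rangle)\rangle^{5/2}}.$$
If $n\langle t\rangle\le1$, this follows from $\Phi(\langle t\rangle)\le\langle t\rangle^{1/2}$. Otherwise it follows from $\Phi(n\langle t\rangle)\ge\min(1,n)^{1/2}\Phi(\langle t\rangle)$. Consequently
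$$\|E\|_{P_-}\lesssim\langle t\rangle\langle\Phi(\langle t\rangle)\rangle^{-5/2}D.$$

Lemma 5(c) gives $U^2\lesssim Y^2+\langle t\rangle^{1+2\delta}\|g\|^2_{P\sqrt\gamma}$. Also $-2\omega'/\omega\ge\langle t\rangle^{-1}$. Lemma 6 and Young's inequality now yield
$$\frac d{dt}(\omega^2Y^2)+c\,\omega^2\langle t\rangle^{-1-2\delta}U^2\le CH^2D^2,$$
where $H=\omega\langle t\rangle^{3/2+\delta}\,\Theta\,\langle\Phi(\langle t\rangle)\rangle^{-5/2}$.

If $d\ge2$, then $\Theta\lesssim\chi$ by (4.6), so $H\lesssim1$.

If $d=1$, then $\Theta\lesssim\chi\,(1+\varepsilon t_L^{1/2+\delta})$ and $\Phi(\langle t\rangle)\ge\Psi(t_L)=\sqrt{\varepsilon t_L}$. Hence
$$H\lesssim\big(t_L^{1/2+4\delta}+\varepsilon\,t_L^{1+5\delta}\big)\langle\varepsilon t_L\rangle^{-5/4}\lesssim\varepsilon^{-2/3}.$$

In both cases, (4.1) gives
$$\int_0^T\langle t\rangle^{-2d-1+4\delta}\chi^{-4}U^2dt\lesssim\varepsilon^{2/3}. \tag{5.5}$$

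*Step 2: the density term.* In the region defining $\mathcal N_{\rm LH}$ we have $r\le3|z'|$. So $\langle r\rangle^N\lesssim\langle\Phi(r)\rangle^{3/2}P_+(|z'|)$. Put $u=(t-s)/\langle t\rangle$, so that $|\xi|=ru$. By (5.1),
$$w_{N-1}|\mathcal N_{\rm LH}|\lesssim\int_0^t\!\!\int u\langle\Phi(r)\rangle^{3/2}e^{-\Delta}\,|w_0\hat E(s,\ell)|\,|(P_+e^\phi\hat g)(s,z')|\,d\ell\,ds.$$
Since $\Delta\gtrsim\Phi(r)\langle s\rangle^{-\delta}u$, we have
$$\int_0^tu^2\langle\Phi(r)\rangle^3e^{-2\Delta}\langle s\rangle^{-1-4\delta}ds\lesssim1.$$
Indeed, where $\langle s\rangle\le\langle t\rangle/2$ we have $u\ge\frac12$, and the integrand is $O(\langle s\rangle^{-1-\delta})$. The remaining part is at most
$$C\langle t\rangle^{-4\delta}\int_0^1u^2\langle\Phi\rangle^3e^{-c\Phi\langle t\rangle^{-\delta}u}du\lesssim1.$$

Cauchy–Schwarz therefore gives
$$|w_{N-1}\mathcal N_{\rm LH}|^2\lesssim\int_0^t\langle s\rangle^{1+4\delta}\|w_0\hat E(s)\|_{L^1}\int|w_0\hat E(s,\ell)|\,|(P_+e^\phi\hat g)(s,z')|^2d\ell\,ds.$$
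Multiply by $|k|$, integrate in $t$ using (2.5), and then integrate in $k$. By (4.2) and (5.5), the result is at most
$$C\int_0^T\langle s\rangle^{1+4\delta}\|w_0\hat E\|_{L^1}^2U^2ds\lesssim\varepsilon^{8/3}.\qquad∎$$

### 5.3 The pointwise norm

**Lemma 10.** $w_\sigma|\mathcal N(t,k)|\lesssim\varepsilon^2$.

*Proof.* Let $j\in\{1,\frac32\}$, and split $\hat E$ at $\langle z_\ell\rangle=B:=\langle t\rangle^{1/12}$.

By the pointwise part of (4.1), the low frequencies contribute at most $C\varepsilon B^j(B/\langle t\rangle)^{3/2}$ to $\|E\|_{\sigma+j}$. Since $N-1=\sigma+5$, the high frequencies contribute at most $C\langle t\rangle^{-1/2}B^{j-9/2}D$. With $\tilde D=\varepsilon\langle t\rangle^{-1}+\langle t\rangle^{-1/2}D$, this gives
$$\|E\|_{\sigma+1}\lesssim\langle t\rangle^{-7/24}\tilde D,\qquad\|E\|_{\sigma+3/2}\lesssim\langle t\rangle^{-1/4}\tilde D.$$

By (4.6), $\Theta\lesssim\chi^{1/2}\langle t\rangle^{1/2+\delta}$. Also $\chi^{1/2}\|E\|_{\sigma+1}\le\|E\|_{\sigma+3/2}$. So (4.5) gives
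$$\|g\|_{\sigma+1}\lesssim\langle t\rangle^\delta\Big(\varepsilon+\int_0^t\langle s\rangle^{1/4+\delta}\tilde D\,ds\Big)\lesssim\varepsilon\langle t\rangle^{1/4+2\delta}.$$

Finally, use $|\xi|\le r$, (5.1), Cauchy–Schwarz in $\ell$, and (2.5):
$$w_\sigma|\mathcal N|\lesssim\int_0^t\|E\|_{\sigma+1}\|g\|_{\sigma+1}ds\lesssim\varepsilon\int_0^t\langle s\rangle^{-1/24+2\delta}\tilde D\,ds\lesssim\varepsilon^2.\qquad∎$$

## 6. Proof of Theorem 1

**Closing the bootstrap.** For $s\le t$ and $y=|k|(t-s)$, Lemma 5(a) gives
$$w_j(t,z_k(t))\le\langle y\rangle^je^{3\Phi(y)}\,w_j(s,z_k(s)).$$
By Lemma 4 and Young's inequality, $\mathcal R$ is bounded in both norms in (4.1). By (2.5), the term $\hat h_0(k,tk)$ is $O(\varepsilon)$ in both norms. Lemmas 8–10 then bound the left side of (4.1) by
$$C_*\varepsilon+C(C_1)\,(A^{-1}+\varepsilon^{1/3})\,\varepsilon,$$
with $C_*$ independent of $C_1$. Choose $C_1=C_*$, then $A$ large, then $\varepsilon_0$ small. This improves (4.1) to $\frac32C_1\varepsilon$.

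**Existence and uniqueness.** Replace $W$ by $W\mathbf 1_{|k|\le n}$, and multiply $\hat\mu$ and $\hat h_0$ by smooth even cutoffs at scale $n$. This changes the bounds in (H1) and the norm of the datum by bounded factors. For large $n$, each new kernel $\kappa_k$ either vanishes or is uniformly close in $\mathcal A$ to the old one. So Lemma 4, and with it every estimate above, holds uniformly in $n$.

For the truncated problem, all derivatives of $E$ are controlled by $\|g\|_{H^0_m}$. The usual iteration gives a smooth solution for as long as this norm stays bounded.

On such a bounded time interval, perform the energy estimate with the weight $\exp(e^{-C't}\min(|z|,n'))$. The shifts $z_\ell$ are bounded. So for large $C'$, independent of $n'$, the commutator is absorbed by the time derivative of the weight, up to a multiple of the energy. Letting $n'\to\infty$ gives $e^{c|z|}\partial_\eta^\alpha\hat g\in L^2$ for some $c>0$. Equations (2.2) and (2.1) then give pointwise exponential decay of $\hat g$ and $\partial_t\hat g$.

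All norms used above are therefore finite and continuous in time. By the continuity argument, (4.1) and (4.6) hold globally for the truncated solutions.

These solutions are bounded in $H^{d+5}_m$ on compact time intervals. The difference of two of them satisfies
$$\tfrac d{dt}\|g-\tilde g\|_{H^0_m}\le C_T\|g-\tilde g\|_{H^0_m}+o(1)$$
as the cutoffs are removed. This uses $\|E-\tilde E\|_{L^2}\lesssim\|g-\tilde g\|_{H^0_m}+o(1)$ and $\langle v\rangle^m\nabla g\in L^2_vL^\infty_x$. So they converge in $C_tH^{d+4}_m$ to a solution of (1.1), and the bounds pass to the limit. The same difference estimate gives uniqueness.

Estimate (1.3) follows from (4.1) and Lemma 5(a). Estimate (1.4) follows from (1.3) and (2.4).

**Scattering for $d\ge2$.** Let $j=\sigma-d-2=N-d-8$. By (4.3) and (4.6), $\Theta\|E\|_{j+1}\lesssim\varepsilon\langle t\rangle^{-2}$. So (4.5) gives $\|g\|_{j+1}\lesssim\varepsilon$. By (2.1), (4.2) and (4.3),
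$$\|\partial_tg\|_{H^j_m}\lesssim\|E\|_j+\langle t\rangle\|w_j\hat E\|_{L^1}\|g\|_{j+1}\lesssim\varepsilon\langle t\rangle^{-d/2-1}.$$
Integration in time gives the claim.

**Modified scattering for $d=1$.** Put $X=x-\int_0^tsE(s,x+sv)\,ds$. Then
$$\partial_t[g(t,X,v)]=-E(t,X+tv)(\mu'+\partial_vg)+t\big[E(t,X+tv)-E(t,x+tv)\big]\partial_xg.$$
By (4.2) and (4.6),
$$|E|\lesssim\varepsilon\langle t\rangle^{-2},\quad|\partial_xE|\lesssim\varepsilon\langle t\rangle^{-3},\quad|X-x|\lesssim\varepsilon\log\langle t\rangle,\quad|\nabla g|\lesssim\varepsilon\langle t\rangle^\delta.$$
The time derivative is thus $O(\varepsilon\langle t\rangle^{-2+2\delta})$. Integration completes the proof. ∎

## 7. Proof of Theorem 2

We construct an echo chain of about $\Psi(r)$ steps, each of which gains a fixed factor. The constants are chosen in this order: $n_0$ large, $c_1$ small, $c_0$ small, $C_0$ large. The condition $\Psi(r)\ge C_0\log r$ forces $r$ to be large and $r\ge L^{d-1}/\varepsilon$. In particular, $L<\infty$ if $d\ge2$.

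We use functions of $(x_1,v)$ only. In this section $k$ is scalar, the spatial Fourier transform is one-dimensional, and $\eta=(\eta_1,\eta')$. The $d$-dimensional transform at $ke_1$ is $L^{d-1}$ times the one-dimensional transform. So it suffices to prove the lower bound for the latter.

### Step 1. The data

Let $\psi(y)=c_\psi\,y^me^{-\nu y^\beta/2}\mathbf 1_{y>0}$, normalized by $\int\psi=1$. Put $X=c_1\Psi(r)$, and let $p$ be the smallest frequency with $p\ge n_0/X$. Define
$$n=pX,\qquad T=\frac rn,\qquad\tau=\frac{pT}n=\frac TX,\qquad I=[p,(1+\delta)p],\qquad b=\frac{e^2n^2}{|I|\,pT}.$$
Here $|I|=\int_Idk\in[\delta p,2p]$. We have
$$p\le\frac{n_0}X+\frac1L\le2,\qquad n_0\le n\le2\sqrt r,\qquad pT=\frac rX\ge\sqrt r.$$
The definition of $\Psi$ gives
$$b\lesssim\frac{pX^3}r\le\frac{n_0X^2+X^3/L}r\lesssim n_0c_1^2\,\varepsilon L^{1-d}. \tag{7.1}$$

Define real functions $g^0$ and $f_0$ as follows. Their Fourier transforms are even in $(k,\eta)$, and for $k\ge0$ they equal
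$$\hat g^0=-b\,\mathbf 1_I(k)\,\psi(-\eta_1)\,e^{-|\eta'|^2},\qquad\hat f_0=\mathbf 1_{[n,(1+\delta)n]}(k)\,\psi(\eta_1-kT)\,e^{-|\eta'|^2}.$$
We take $h_0=g^0+\alpha f_0$, with $\alpha>0$ chosen in Step 4.

The density trace of $g^0$ vanishes for all $t\ge0$, and that of $f_0$ vanishes for $0\le t\le T$. So $g=h_0$ and $\rho=0$ on $[0,T]$.

From now on $T\le t\le(1+\delta)T$ and $k>0$. Put $f=g-g^0$. Equation (2.2) becomes
$$\hat\rho=\mathcal R(\alpha S+\mathcal B\hat\rho+\mathcal N_f). \tag{7.2}$$
Here $S=\mathbf 1_{[n,(1+\delta)n]}(k)\,\psi(k(t-T))$, the term $\mathcal N_f$ is $\mathcal N$ with $g$ replaced by $f$, and
$$\mathcal Bu(t,k)=b\int_{k+I}\int_T^tW(\ell)\,k(t-s)\,\psi(kt-\ell s)\,u(s,\ell)\,\ell\,ds\,d\ell.$$
Frequencies with $k-\ell\in I$ do not contribute, because for them $kt-\ell s>0$. On the support of the kernel, $y=kt-\ell s>0$ and
$$y+pT\le k(t-s)=y+(\ell-k)s\le y+(1+\delta)^2pT. \tag{7.3}$$

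### Step 2. An upper bound for the linear growth

On any interval $[T,t_2]$, let
$$\|u\|_*=\big\|\langle k\rangle\sup_te^{-3(t-T)/\tau}|u(t,k)|\big\|_{L^2(k>0)}.$$
By (7.3), $(t-s)/\tau\ge n/k$. Since $pT$ is large, we also have $\int k(t-s)\psi(y)\,\ell\,ds\le(1+\delta)^3pT$. Moreover $W(\ell)\le k^{-2}$ and $b|I|pT=e^2n^2$.

Together with Lemma 4, this bounds the weighted supremum of $\mathcal{RB}u$ at $k$ by
$$(1+Ck^{-2})(1+\delta)^3e^2(n/k)^2e^{-3n/k}$$
times the average over $\ell\in k+I$ of the weighted supremum of $u$. Since $\max_{x>0}e^2x^2e^{-3x}=4/9$, the displayed factor is at most $\frac12$ for $n_0$ large. Thus $\|\mathcal{RB}u\|_*\le\frac12\|u\|_*$.

Now let $u=\sum_{j\ge0}(\mathcal{RB})^j\mathcal RS$. Each application of $\mathcal B$ lowers $k$ by at least $p$, and neither $\mathcal B$ nor $\mathcal R$ lowers $kt$. So the sum is finite, and $u$ is supported in
$$\Sigma=\{0<k\le(1+\delta)n,\ r\le kt\le2r\}.$$
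By (7.2),
$$\|\hat\rho-\alpha u\|_*\lesssim\|\mathcal N_f\|_*. \tag{7.4}$$

### Step 3. A lower bound for the linear growth

Since $\mu$ is even, $G_k$ is real. For $y'\ge0$ we have $\psi(y-y')\le e^{\nu y'^\beta/2}\psi(y)$. So for $k\ge n_0$, Lemma 4 gives
$$|G_k|*\psi\le\delta\psi,\qquad|G_k|*(y\psi)\le\delta\,y\psi.$$
As a function of $t$, the kernel of $\mathcal B$ is a nonnegative combination of $\psi(y)$ and $y\psi(y)$. Downward induction in $k$ therefore gives
$$u\ge(1-\delta)(S+\mathcal Bu)\ge0\qquad(k\ge n).$$

Put $\tau'=(1+\delta)^3\tau$ and $J=\lfloor\delta X/4\rfloor$, so that $(J+1)\tau'\le\delta T$. For $0\le j\le J$, let
$$I_j=[n,(1+\delta)n-2jp],\qquad m_j=\inf_{k\in I_j}\int_T^{T+(j+1)\tau'}k\,u(t,k)\,dt.$$
We use three facts.

- If $k\in I_{j+1}$, then $k+I\subset I_j$.
- As $t$ runs over $[s,s+\tau']$, the variable $y$ covers $[0,\delta pT]$. This interval carries at least $1-\delta$ of the mass of $\psi$.
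- $W(\ell)\ge(1+\delta)^{-3}n^{-2}$ on $I_0$.

With (7.3), they give $m_0\ge(1-\delta)^2$ and
$$m_{j+1}\ge(1-\delta)^2(1+\delta)^{-3}e^2\,m_j\ge e^{1.9}m_j.$$

Write $[u]_t=\|\langle k\rangle\sup_{s\le t}|u(s,k)|\|_{L^2(k>0)}$. Since $I_J\supset[n,(1+\delta/2)n]$, we get $[u]_{T+(J+1)\tau'}\gtrsim e^{1.9J}/r$. As $1.9-\frac32(1+\delta)^3>\frac13$,
$$\max_{T\le t\le(1+\delta)T}e^{-3(t-T)/(2\tau)}[u]_t\gtrsim e^{J/3}/r. \tag{7.5}$$

### Step 4. The nonlinear solution

Let $t_1$ attain the maximum in (7.5), so that $t_1\le2T\le r$. Set
$$\alpha=r^{-7}/[u]_{t_1},\qquad\mathcal E(t)=r^{-7}e^{-3(t_1-t)/(2\tau)}.$$
Then $[\alpha u]_t\le\mathcal E(t)$ on $[T,t_1]$, with equality at $t_1$. Also
$$\alpha\le Cre^{-J/3}\mathcal E(T)\le\mathcal E(T). \tag{7.6}$$

Suppose that $[\hat\rho]_t\le2\mathcal E(t)$ on $[T,t_2]$, for some $t_2\le t_1$. Then $\|E(t)\|_{H^2}\lesssim\mathcal E(t)$. The function $f$ solves
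$$\partial_tf+E(t,x_1+tv_1)\,(\partial_{v_1}-t\partial_{x_1})(\mu+g^0+f)=0.$$
The $H^2_m$ energy estimate, with $H^1_{x_1}\subset L^\infty_{x_1}$ and $t\le r$, gives
$$\tfrac d{dt}\|f\|_{H^2_m}\lesssim r^3\|E\|_{H^2}\,(1+\|f\|_{H^2_m}).$$
Since $\|f_0\|_{H^2_m}\lesssim r^3$, it follows that $\|f(t)\|_{H^2_m}\lesssim r^4\mathcal E(t)$. All higher Sobolev norms stay finite by induction, because $\|E\|_{H^j}\lesssim\|f\|_{H^{j-1}_m}$. So the smooth solution continues.

By (2.5) and the algebra property of $H^2_{x_1}$,
$$\|\mathcal N_f\|_*\lesssim r\int_T^{t_2}e^{-3(s-T)/\tau}\|E\|_{H^2}\|f\|_{H^2_m}\,ds\lesssim r^6\mathcal E(T)^2.$$
Now (7.4) yields
$$[\hat\rho-\alpha u]_t\lesssim r^6\mathcal E(t)^2\le r^{-1}\mathcal E(t).$$
For large $r$ this improves the assumption, so it holds up to $t_1$. The restriction of $\hat\rho$ to $\Sigma$ therefore has $[\,\cdot\,]_{t_1}$-norm at least $r^{-7}/2$. Since $k\le2n\le4\sqrt r$ on $\Sigma$,
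$$\sup_{\Sigma\cap\{t\le t_1\}}|\hat\rho|\ge c\,r^{-7}n^{-3/2}\ge r^{-8}.$$

### Step 5. The size of the datum

Take $c_0\le\nu/4$. Since $\Psi(y)\le y^\beta$, (7.1) gives
$$\|g^0\|_{N,c_0\Psi}\le CL^{d-1}b\le\varepsilon/2$$
once $c_1$ is small. Next use the subadditivity of $\Psi$, (7.6) and $L^{d-1}\le\varepsilon r$:
$$\alpha\|f_0\|_{N,c_0\Psi}\lesssim\alpha L^{d-1}r^{N+1}e^{2c_0\Psi(r)}\lesssim\varepsilon\,r^{N+3}\exp\big((2c_0-\delta c_1/12)\Psi(r)\big).$$
This is at most $\varepsilon/2$ if $c_0\le\delta c_1/48$ and $C_0$ is large. Theorem 2 follows. ∎

## 8. Proof of Corollary 3

Repeat Sections 4–6 on $[0,T]$ with $\Phi\equiv0$. For $d\ge2$, relation (3.1) entered the bootstrap only in Step 3 of Lemma 8. In its place, (5.2) gives directly
$$\sum_qJ_q\lesssim\varepsilon(1+TL^{1-d}).$$
So the bootstrap closes for $T\le cT_0$.

Conversely, take $r=CT_0\log^3T_0$. Then $\Psi(r)\ge(r/T_0)^{1/3}\ge C_0\log r$ when $C$ is large. Theorem 2 gives a datum with $\|h_0\|_{N,0}\le\varepsilon$ that violates the estimate by time $r$. ∎
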